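\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\ImO}{\operatorname{Im}\Omega}
\newcommand{\flux}{\operatorname{flux}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ep}{\epsilon}
\newcommand{\sect}[1]{\section{\normalfont\textsc{#1}}}
\newcommand{\subsect}[1]{\subsection{\normalfont\textsc{#1}}}

\begin{document}

\title{\large\bf A GROMOV--LEES THEOREM FOR SPECIAL LAGRANGIAN IMMERSIONS IN CALABI--YAU HYPERSURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small\textsc{Abstract.} For each $m\geq3$ we find an open set of Calabi--Yau hypersurfaces $M\subset\BC\BP^{m+1}$ with the following property. Every closed oriented $m$-manifold $Y$ with $TY\otimes\BC$ trivial has a special Lagrangian (SL) immersion in $M$, for the Ricci-flat metric. The manifold $M$ does not depend on $Y$. The condition on $Y$ is also necessary if $m\leq4$ or if $H_1(Y,\BZ)$ is torsion-free, so in these cases $Y$ has an SL immersion in $M$ exactly when it has a Lagrangian one. The proof turns an arbitrary closed graded Lagrangian in $\BC^m$ into an Asymptotically Conical SL $m$-fold by repeatedly inserting small Lawlor necks, and then closes its ends with long chains of SL spheres. As an application, $M$ contains immersed SL copies of all homotopy $m$-spheres, and for $m\geq4$ it contains immersed SL $m$-folds with any finitely presented fundamental group.}

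\sect{Introduction}

Special Lagrangian (SL) submanifolds are the Lagrangian submanifolds of a Calabi--Yau manifold on which the holomorphic volume form has constant phase. They minimize volume \cite{HL}, they are the fibres in the SYZ picture of mirror symmetry \cite{SYZ}, and Joyce \cite{Jcount} has proposed counting them. One of the first questions about them is which manifolds occur.

For Lagrangian immersions this question has a topological answer. By the theorem of Gromov \cite{Gr} and Lees \cite{Lees}, a closed $m$-manifold $Y$ has a Lagrangian immersion in $\BC^m$ if and only if $TY\otimes\BC$ is trivial. The SL condition adds an elliptic equation, in a Ricci-flat metric which is not known explicitly. Its solutions are real analytic, and they are rigid when $b^1(Y)=0$ \cite{McL}. Compact examples are usually found by symmetry or by gluing, and their topology is dictated by the construction. For instance Chan \cite{Chan}, building on Joyce's theory \cite{J3,J5}, glues Asymptotically Conical (AC) SL 3-folds into singular ones while resolving the ambient space. The manifolds obtained in this way are limited by the supply of AC models, and by the supply of compact pieces to attach to their ends.

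In this paper we construct enough of both to show that, in suitable Calabi--Yau manifolds, the elliptic equation imposes no further condition on $Y$. Our main result, Theorem \ref{main}, gives for each $m\geq3$ a nonempty open set of hypersurfaces $M\subset\BC\BP^{m+1}$ of degree $m+2$, such that \emph{each of them contains an immersed SL copy of every closed oriented $m$-manifold $Y$ with $TY\otimes\BC$ trivial}. The phases of these copies are dense in an interval. If $m\leq4$ or $H_1(Y,\BZ)$ is torsion-free, the condition on $Y$ is necessary as well (Theorem \ref{iff}). Our hypersurfaces lie near the Fermat hypersurface, and we make no claim that the immersions are embeddings.

The proof has two halves. The first takes place in $\BC^m$. We start from a Gromov--Lees immersion of $Y$, whose phase may oscillate by any amount. Inserting a fine array of Lawlor necks where the phase is largest lowers its maximum by a definite amount. This creates new planar ends, but on the underlying manifold it only makes punctures. After finitely many steps the phase is small, and a last array of necks lets us solve the SL equation by the maximum principle. We obtain an AC SL $m$-fold diffeomorphic to $Y$ minus a finite set.

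The second half closes each end with a disc in a fixed $M$. The disc must have a prescribed position and carry a prescribed flux, although SL spheres are rigid. We therefore work first with infinite chains of spheres, whose fluxes are continuous parameters. At the very end we terminate the chains, using an irrationality property of the periods of $M$.

We fix notation in \S\ref{s2}. In \S\ref{s3} we prove a perturbation theorem whose constants do not depend on the length of a chain, and \S\ref{s4} contains the gluing estimates. The first half of the proof occupies \S\ref{s5} and \S\ref{s6}. The spheres are described in \S\ref{s7} and the chains in \S\ref{s8}. We prove the main result in \S\ref{s9} and give applications in \S\ref{s10}.

Connected sums along Lawlor necks \cite{Law} were developed by Butscher \cite{But}, Y.-I.~Lee \cite{YLee}, D.~Lee \cite{DLee} and Joyce \cite{J5}, and our \S\ref{s3} and \S\ref{s4} follow the scheme of \cite{J3,Chan}. Pacini \cite{Pac} glues planes in $\BC^m$ in this way. The real loci of the Fermat quintic and their intersections are studied in \cite{BDLR,Sal}. Other constructions give tori \cite{Bry}, vanishing spheres \cite{HS}, SL 3-folds in K3 fibrations \cite{CL,CPS}, lifts of tropical curves \cite{CLL}, and branched covers defined by nondegenerate $\BZ_2$-harmonic 1-forms \cite{He}. The repeated local improvement in \S\ref{s5} is in the spirit of Lohkamp's work on negative Ricci curvature \cite{Loh}. The absorbing effect of many small necks, used in \S\ref{s6}, is familiar from perforated domains \cite{CM}.

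\sect{Review of special Lagrangian geometry}\label{s2}

Throughout, $m\geq3$, and $(M,J,\omega,\Omega)$ is either $\BC^m$ or a compact Ricci-flat Calabi--Yau $m$-fold. Submanifolds are immersed, and closed manifolds are connected. We normalize $\Omega$ so that $\Omega|_N=e^{i\theta}dV$ on each oriented Lagrangian $N$. We call $N$ \emph{graded} if a real-valued \emph{phase} $\theta$ has been chosen, and \emph{SL of phase $\varphi$} if $\theta\equiv\varphi$. The phase of an SL $m$-fold is $0$ unless we say otherwise. We write $\Delta=d^*d$, and fix a smooth cut-off $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\begin{thm}[Gromov \cite{Gr}, Lees \cite{Lees}]\label{GL}
Let $Y$ be a closed $m$-manifold. Every isomorphism of complex bundles $TY\otimes\BC\to Y\times\BC^m$ is homotopic to the complexified derivative of a Lagrangian immersion $Y\to\BC^m$.
\end{thm}

If $Y$ is oriented, we can multiply one component of the isomorphism by a function $Y\to\BC^*$ to make its determinant positive on oriented frames. The immersion can then be graded.

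\subsect{Planar ends and Lawlor necks}

If $\Sigma$ is a closed oriented $(m-1)$-manifold in $\BC^m$, or in a small ball of $M$, we put $\flux(\Sigma)=\int_\Sigma\beta$, where $d\beta=\ImO$ on the ball.

\begin{definition}
An \emph{AC SL $m$-fold} will mean a connected SL $m$-fold $L$ in $\BC^m$ which, outside a compact set, consists of finitely many ends of the following form. The $i$th end is the graph of $df_i$ over the exterior of a ball in an affine SL plane $\Pi_i+b_i$, where
\begin{equation}\label{end}
f_i=\kappa_ir^{2-m}+O(r^{1-m}),
\end{equation}
with the corresponding estimates on derivatives. The \emph{flux} $q_i$ of the end is that of a large sphere in it, oriented as the boundary of the compact part. The \emph{completion} $\hat L$ is the closed manifold obtained by cutting each end along a large round sphere and attaching a standard disc.
\end{definition}

We have $q_i=(2-m)\operatorname{vol}(S^{m-1})\kappa_i$ and $\sum q_i=0$. Over a plane the SL equation gives $\Delta f=O(|\nabla^2f|^3)$. By iterating this, (\ref{end}) holds up to an additive constant as soon as $|\nabla^kf_i|=O(r^{-1/2-k})$ for $k\geq1$.

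\begin{definition}
An ordered pair $(\Pi,\Pi')$ of SL planes is \emph{positive} if, ignoring orientations, it is $\mathrm{SU}(m)$-equivalent to $(\BR^m,\diag(e^{-i\phi_j})\BR^m)$ with $\phi_j\in(0,\pi)$ and $\sum\phi_j=\pi$. It is \emph{negative} if $(\Pi',\Pi)$ is positive.
\end{definition}

Both conditions are open, and are preserved by unitary maps of determinant $\pm1$. Given such a pair and a number $F\neq0$ of the same sign, there is a \emph{Lawlor neck}: an AC SL $m$-fold with completion $S^m$ and two ends, asymptotic to $\Pi$ and $\Pi'$, with fluxes $-F$ and $F$. See \cite{Law} and \cite[\S6.4, \S9]{J5}. The necks are explicit, and vary in a compact family when $(\Pi,\Pi',F)$ does.

\subsect{Lagrangian neighbourhoods}

Let $\rho$ be a positive function on a Lagrangian $N$, which changes by a bounded factor on balls of radius $c\rho$, and is at most $1$ if $M$ is compact. We say $N$ has \emph{bounded geometry at scale $\rho$} if the $k$th derivative of its second fundamental form is at most $C_k\rho^{-1-k}$. The normal exponential map and Moser's argument then give a Lagrangian neighbourhood $\{|\alpha|<c\rho\}\subset T^*N\to M$. This construction is local, has uniform estimates after rescaling by $\rho^{-1}$, and is the standard one over a plane.

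Write $\Gamma(\alpha)$ for the Lagrangian graph of a small closed 1-form $\alpha$, and $\Sigma_\alpha$ for the part of it over $\Sigma\subset N$. The homotopy formula for the path $\Gamma(s\alpha)$, $0\leq s\leq1$, gives
\begin{equation}\label{hom}
\begin{split}
\ImO|_{\Gamma(\alpha)}&=\ImO|_N+d*(\alpha+Q(\alpha)),\\
\flux(\Sigma_\alpha)&=\flux(\Sigma)+\int_\Sigma*(\alpha+Q(\alpha)).
\end{split}
\end{equation}
Here $Q(\alpha)=(\cos\theta-1)\alpha+E(x,\alpha/\rho,\nabla\alpha)\alpha$, where $E$ is smooth with uniform bounds and $E(x,0,0)=0$. The phase of $\Gamma(\alpha)$ is
\begin{equation}\label{phase}
\theta-d^*\alpha+O(\rho^{-2}|\alpha|^2+|\nabla\alpha|^2).
\end{equation}

\begin{lem}\label{reg}
Suppose $N$ has bounded geometry at scale $1$ on a ball of fixed radius, and $\Gamma(df)$ is SL there, with $|df|+|\nabla df|$ sufficiently small. Then for $k\geq1$ the $C^k$-norm of $df$ on the ball of half the radius is at most $C_k(\|f\|_{L^1}+\|\theta\|_{C^k})$.
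\end{lem}

\begin{proof}
The graph is minimal, so Allard's theorem \cite{All} and elliptic regularity bound all its derivatives in the interior. Thus $f$ solves a linear elliptic equation with smooth bounded coefficients and right hand side $\sin\theta$, and interior estimates apply.
\end{proof}

We shall also use this lemma at other scales, by dilation.

\sect{An analytic existence result}\label{s3}

The theorem of this section plays the role of \cite[Thm.~5.3]{J3}. It applies to very long Lagrangians, and to noncompact ones.

\begin{definition}\label{div}
Let $N$ be a complete connected Lagrangian. Take a locally finite, possibly empty, family of disjoint \emph{collars} $A\cong S^{m-1}\times[0,1]$, each of which separates $N$. The components $B$ of their complement are the \emph{blocks}. They are the vertices of a tree, whose distance we write as $|B-B'|$. Let $B^+$ be the union of $B$ and the adjacent collars, and assign to each block a \emph{scale} $t_B\in(0,1]$. These data form a \emph{division} with constant $K$ if
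\begin{itemize}
\item[(a)] each collar has Poincar\'e constant at most $K$, and carries a function with gradient at most $K$ equal to $0$ and $1$ near its two boundary components;
\item[(b)] at most $K$ blocks lie at any given distance from any given block;
\item[(c)] $t_B\leq K(1+|B-B'|)\,t_{B'}$ for all $B,B'$;
\item[(d)] $N$ has bounded geometry at scale $t_B$ on $B^+$, uniformly in $B$.
\end{itemize}
\end{definition}

Let $|\cdot|_{k,B}$ be the $C^{k,1/2}$-norm on $B^+$, with each derivative weighted by $t_B$. For 1-forms define
\begin{gather*}
[V]=\sup_B\,t_B^{-(m+2)/2}\|V\|_{L^2(B^+)},\\
\|\alpha\|=[\alpha]+\sup_B\,t_B^{-1}|\alpha|_{1,B},\qquad \|V\|_*=[V]+\sup_B|d^*V|_{0,B}.
\end{gather*}
A \emph{test form} is an exact $L^2$ 1-form supported in finitely many of the sets $B^+$.

\begin{lem}\label{proj}
If $\|V\|_*<\infty$, there is a unique exact 1-form $\Pr V$ with $[\Pr V]<\infty$ such that $V-\Pr V$ is orthogonal to all test forms. It satisfies $\|\Pr V\|\leq C\|V\|_*$, where $C$ depends only on $K$ and the bounds in \textnormal{(d)}.
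\end{lem}

\begin{proof}
We use a weighted energy estimate of Saint-Venant type. Suppose $\alpha=df$ has the defining properties, and fix a block $B_0$. For small $\gamma,\ep>0$ let $h$ equal $\max(e^{-\gamma|B-B_0|}-\ep,0)$ on each block $B$, and interpolate across the collars using (a). Let $f_A$ be the mean of $f$ on $A$. Since each collar separates $N$,
\[
h\alpha+\sum_A(f-f_A)\,dh|_A=d(hf)-\sum_Af_A\,dh|_A
\]
is a test form. Pair it with $\alpha-V$. By (a), the term from a collar $A\subset B^+$ is at most $C\gamma e^{-\gamma|B-B_0|}\int_A(|\alpha|^2+|V|^2)$. All sums converge by (b) and (c), so we may let $\ep\to0$. For $\gamma$ small the terms in $\alpha$ are absorbed, and
\[
\|\alpha\|^2_{L^2(B_0^+)}\leq C\sum_Be^{-\gamma|B-B_0|}\|V\|^2_{L^2(B^+)}\leq Ct_{B_0}^{m+2}[V]^2.
\]
This proves uniqueness and $[\alpha]\leq C[V]$. For existence, truncate $V$ to finitely many blocks, project orthogonally to the exact $L^2$ forms, and take a weak limit. Finally $\Delta f=d^*V$, so Schauder estimates on balls of radius $ct_B$ bound $\|\alpha\|$.
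\end{proof}

\begin{thm}\label{exist}
There is $C>0$, depending only on $K$ and the bounds in \textnormal{(d)}, such that the following holds for all $\delta\leq1/C$. Suppose $\operatorname{Re}\Omega|_N>0$ and
\[
\ImO|_N=d*V,\qquad\|V\|_*\leq\delta/2C.
\]
Then there is an exact 1-form $\alpha$ with $\|\alpha\|\leq C\|V\|_*$, depending smoothly on $V$, such that $\Gamma(\alpha)$ is SL and
\begin{equation}\label{corr}
\flux(\Sigma_\alpha)=\flux(\Sigma)-\int_\Sigma*V
\end{equation}
for every cross-section $\Sigma$ of a collar. If all blocks are relatively compact, it is the only exact form with $\|\alpha\|\leq\delta$ whose graph is SL and satisfies \textnormal{(\ref{corr})}.
\end{thm}

Our collars will always lie in small balls of $M$, so that these fluxes are defined. We call the right side of (\ref{corr}) the \emph{corrected flux} of $\Sigma$. We always take $\delta$ small enough for Lemma \ref{reg} to apply.

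\begin{proof}
We solve $\alpha=-\Pr(V+Q(\alpha))$. The hypothesis makes $\theta$ small, and by (d) and interpolation its first two scaled derivatives are small too. The formula for $Q$ then gives $[Q(\alpha)-Q(\alpha')]\leq o(1)\|\alpha-\alpha'\|$ on the ball $\|\alpha\|\leq\delta$, as $\delta\to0$. By (\ref{hom}), $d^*Q(\alpha)$ is a smooth function of $(x,\alpha/\rho,\nabla\alpha)$ alone, with linear part $d^*((\cos\theta-1)\alpha)$. Hence the same bound holds for $\|Q(\alpha)-Q(\alpha')\|_*$.

The contraction principle gives a unique solution in the ball, smooth in $V$. The form $*(\alpha+V+Q(\alpha))$ is closed, so $\Gamma(\alpha)$ is SL, and $\alpha$ is smooth. Testing against the function in (a) shows that this form has integral zero over $\Sigma$, which is (\ref{corr}). Conversely, if the blocks are relatively compact, these two properties and Stokes' theorem imply $\Pr(\alpha+V+Q(\alpha))=0$.
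\end{proof}

\sect{Gluing in AC SL $m$-folds}\label{s4}

Let $L$ be an AC SL $m$-fold, and $t>0$ a small parameter. Take a Darboux chart about $p\in M$ in which the metric and $\Omega$ at $p$ are standard, up to errors $o(1)$ as $t\to0$. For each end of $L$ suppose we are given a \emph{sheet} $D_i$. By this we mean a Lagrangian ball of fixed small radius $2r_0$, centred within $O(t)$ of $p$, with bounded geometry at scale $1$ and phase $O(t^m)$ in every $C^k$, such that $t^{-1}D_i\to\Pi_i+b_i$. All the data, including the Calabi--Yau structure, may vary in compact families, and our estimates are uniform in them.

On compact sets $t^{-1}D_i$ is the graph of $dh_i$ over $\Pi_i+b_i$, with $h_i\to0$. Fix a large $R$, and join $L$ to $t^{-1}D_i$ by the graph of
\[
d\big(\chi(r/R)f_i+(1-\chi(r/R))h_i\big).
\]
Scale back by $t$, and let $U$ be the compact part of the result bounded by the spheres $\Sigma_i\subset D_i$ of radius $r_0$. For small $t$ it has bounded geometry at scale $t$, with constants independent of $R$. If the sheets lie in separate manifolds, we have formed their connected sum with $\hat L$.

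\begin{lem}\label{glue}
Given bounded numbers $q_i'$ with $\sum q_i'=0$, there is a 1-form $V$ on $U$, affine in $q'$, such that $\ImO|_U=d*V$ and $\Sigma_i\subset\partial U$ has corrected flux $t^mq_i'$. Near $\partial U$ we have $V=O(t^m)$ in every $C^k$. Taking $U$ as a single block of scale $t$,
\[
\limsup_{t\to0}\|V\|_*\leq C\big(R^{-1/2}+|q'-q|\big).
\]
\end{lem}

\begin{proof}
On compact sets $t^{-1}U$ converges to the Lagrangian $U_0$ obtained from $L$ by cutting off the $f_i$. Let $\nu_i=O(r^{1-m})$ be the closed $(m-1)$-form of total integral $1$ pulled back radially from the unit sphere. The form $\ImO|_{U_0}$ is supported on the annuli $R\leq r\leq2R$. On the $i$th annulus it has size $O(R^{-m})$ and integral $-q_i$. So it equals $d\xi$, where $\xi$ vanishes for $r\leq R$, is $O(R^{1-m})$ on the annuli, and equals $-q_i\nu_i$ for $r\geq2R$. Since $\sum(q_i-q_i')=0$, we may add a closed form equal to $(q_i-q_i')\nu_i$ on each end outside a fixed compact set. Then $\|\xi\|_{L^2}\leq C(R^{-1/2}+|q'-q|)$.

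Write $\ImO|_{D_i}=d\gamma_i$ with $\gamma_i=O(t^m)$, so that $\flux(\Sigma_i)=\int_{\Sigma_i}\gamma_i$. Put $*V=\gamma_i-t^mq_i'\nu_i$ for $r\geq3Rt$, and join this to the rescaled $\xi$ by a cut-off. On $t^{-1}U$ the remaining error in $\ImO=d*V$ is supported in a fixed compact set and tends smoothly to zero. Its integral vanishes, because $\int_U\ImO=\sum\flux(\Sigma_i)$ and $\sum q_i'=0$. It is therefore removed by a compactly supported correction of size $o(1)$.
\end{proof}

To extend $V$ beyond $U$ we use an elementary lemma.

\begin{lem}\label{move}
Let $N$ be connected, with bounded geometry at scale $1$, and complete apart from finitely many boundary spheres as above. Let $\psi$ be an $m$-form with compact support at a fixed distance from $\partial N$, and with $\int\psi=0$ if $N$ is compact. Then $\psi=d\xi$, where $\xi$ is linear in $\psi$, vanishes near $\partial N$, and satisfies $|\xi|\leq C(\|\psi\|_{C^1}+\|\psi\|_{L^1})$.
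\end{lem}

\begin{proof}
Use a cover by balls of uniform size and bounded overlap. By a partition of unity and the Poincar\'e lemma, we may suppose $\psi$ is a combination of standard bump forms, one in each ball. Move the bumps along a spanning tree of the nerve of the cover, to a root or along a ray to infinity. Each edge carries total mass at most $\|\psi\|_{L^1}$.
\end{proof}

Thus, if a sheet lies in a noncompact SL $m$-fold of bounded geometry, $V$ extends over that $m$-fold with size $O(t^m)$. Suppose instead that several gluings use disjoint sheets of one closed Lagrangian $S$ of phase $O(t^m)$. Let $\Phi_i$ be their corrected fluxes, oriented \emph{out of} $S$ and towards the necks. By Stokes' theorem and Lemma \ref{move}, $V$ extends over the rest of $S$ with size $O(t^m)$ provided
\begin{equation}\label{bal}
\sum\Phi_i=-\int_S\ImO.
\end{equation}
On blocks of bounded volume these extensions contribute $o(1)$ to $\|V\|_*$, as $m>(m+2)/2$. So Theorem \ref{exist} applies if we take $R$ large and $|q'-q|$ small, and then $t$ small.

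Next we find how the solution displaces $S$. Let $G_x$ be the Green's function of $S$, with $\Delta G_x=\delta_x-1/\operatorname{vol}(S)$.

\begin{lem}\label{green}
Suppose Lawlor necks of scale comparable to $t$ are attached to $S$ at distinct points $x_i$, with $R$ fixed. Suppose $S$ has phase $O(t^{m+1})$ in every $C^k$, and meets boundedly many blocks, all of scale comparable to $t$. Then the solution given by Theorem \ref{exist} satisfies
\[
\alpha=\sum\Phi_i\,dG_{x_i}+o(t^m)
\]
in $C^k$ on compact subsets of $S\setminus\{x_i\}$.
\end{lem}

\begin{proof}
Let $S_t$ be $S$ with the balls of radius $3Rt$ about the $x_i$ removed. On $S_t$ we have $\alpha=df$, with $|\alpha|\leq Ct$ and $\|\alpha\|_{L^2}\leq Ct^{(m+2)/2}$. Lemma \ref{reg} at scale $t$ gives $\|\nabla\alpha\|_{L^2}\leq Ct^{m/2}$. Hence $\|Q(\alpha)\|_{L^1(S_t)}=O(t^{m+1})$. Extend $f$ over the balls with $|df|\leq Ct$.

Given $h$ with $\|h\|_{C^1(S)}\leq1$, change it within distance $4Rt$ of each $x_i$ to get $h_t$, with bounded gradient and equal to $h(x_i)$ on the removed ball. Integrating by parts and using (\ref{hom}),
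\begin{align*}
\int_S\langle df,dh\rangle&=\int_{S_t}\langle\alpha+Q(\alpha),dh_t\rangle+O(t^{m+1})\\
&=\sum\Phi_ih(x_i)+O(t^{m+1}).
\end{align*}
The Green's operator maps $L^\infty$ to $C^1$, so $f-\sum\Phi_iG_{x_i}$ is within $O(t^{m+1})$ of a constant in $L^1$. Lemma \ref{reg} now bounds $t^{-m}\alpha$ in every $C^k$ away from the $x_i$, and the result follows by interpolation.
\end{proof}

\sect{Lowering the phase of a Lagrangian}\label{s5}

In this section and the next we work in $\BC^m$.

\begin{definition}
A connected graded Lagrangian $\Lambda$ is \emph{flat-ended} if, outside a compact set, it consists of finitely many exteriors of balls in affine planes, on which $\theta=0$. We allow $\Lambda$ to be closed, and define $\hat\Lambda$ as before.
\end{definition}

\begin{lem}\label{turn}
Let $P_s$, $0\leq s\leq1$, be a path of graded Lagrangian planes. A flat end parallel to $P_0$ can be changed, arbitrarily far out, into a flat end parallel to $P_1$, keeping all its graded tangent planes arbitrarily close to the path. The completion is unchanged.
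\end{lem}

\begin{proof}
Subdivide the path finely. Each plane is the graph of $dh$ over the previous one, for a small quadratic form $h$. Pass from one to the next by the graph of $d((1-\chi(r/R))h)$, using a much larger $R$ at each step.
\end{proof}

\subsect{Inserting an array of necks}\label{array}

Fix a compact family $\mathcal L$ of images of Lawlor necks under $\mathrm U(m)$. We suppose each $L\in\mathcal L$ has a chosen \emph{first end}, which is the graph of $du$ over a Lagrangian plane, with $u=\pm r^{2-m}+O(r^{1-m})$. Let $\rho_L\geq1$ be smooth and equal to $r$ far out on both ends.

\begin{lem}\label{vlem}
For $R_1$ large, each $L\in\mathcal L$ carries a bounded function $v$, equal to $-r^{3/2-m}$ on the part $r\geq R_1$ of the first end, with
\[
\Delta v>0,\qquad\Delta v\geq c\big(|\nabla^2v|+|dv|/\rho_L\big).
\]
\end{lem}

\begin{proof}
Let $v_0$ equal $-r^{3/2-m}$ far out on the first end and $r^{-1/2}$ far out on the second. It satisfies both inequalities outside a compact set. Choose $e$ of compact support with $\Delta v_0+e>0$ everywhere, and solve $\Delta v_1=e$ with $v_1=O(r^{2-m})$. The harmonic function tending to $0$ on the first end and $1$ on the second is positive, so it has a nonzero $r^{2-m}$ term on the first end. Subtracting a multiple of it, we arrange that $v_1=O(r^{1-m})$ there. Take $v=v_0+v_1$, with $v_1$ cut off far out on the first end. The constants are uniform, since $\mathcal L$ is compact.
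\end{proof}

Let $\eta>0$ be small. Let $\Lambda$ be flat-ended, and dilated until its second fundamental form and sufficiently many of its derivatives are at most $\eta^{2m}$. Let $Z\subset\Lambda$ be a finite set with mutual intrinsic distances at least $10$. For each $z\in Z$ choose a graded plane $P_z$ within $\eta^{2m}$ of $T_z\Lambda$, and necks $L_z^\pm\in\mathcal L$ whose first ends are graphs over $P_z$, with potentials $u^\pm=\pm r^{2-m}+O(r^{1-m})$.

First change $\Lambda$ by $O(\eta^{2m})$ on each ball $B_4(z)$, so that it coincides with $z+P_z$ on $B_3(z)$. Choose two opposite points $z^\pm$ at distance $\ell=\eta^{3/4}$ from $z$, and call them \emph{neck points}. Write $\rho_y$ for the distance in $\Lambda$ from a neck point $y$. If $h$ is a function, let $h^\flat$ be obtained by subtracting $\chi(\rho_y/R_1\eta)(h-h(y))$ for every neck point $y$ at which $h$ is smooth. Put $u_z^\pm(x)=\eta^2u^\pm((x-z^\pm)/\eta)$. Replace $B_1(z)$ by the graph of
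\[
d\Big(\chi(2|x-z|)\big((u_z^+)^\flat+(u_z^-)^\flat\big)\Big)
\]
over the region $\rho_{z^\pm}\geq R_1\eta$, continued by the rest of $z^++\eta L_z^+$ and $z^-+\eta L_z^-$.

This gives a graded Lagrangian $N$ with $\hat N=\hat\Lambda$. We call the part lying over $\Lambda$ the \emph{base}, and the remaining pieces the \emph{necks}. On the base put
\[
\rho=\min\big(40,\min_y\rho_y\big),\qquad\mu=(\eta/\rho)^{m+1/2},
\]
and on the necks put $\rho=\eta\rho_L$. Then $N$ has bounded geometry at scale $\rho$.

\begin{prop}\label{barrier}
Fix $R_1$ large. For small $\eta$ the following hold, with constants independent of $\eta$, $\Lambda$ and $Z$.
\begin{itemize}
\item[\textnormal{(i)}] The necks at $z$ have the phase of $P_z$. On the base, $\theta_N-\theta_\Lambda$ is supported in $\{\rho\leq5\}$, and it and its scaled first derivative are $O(\eta^{1/4}\mu)$.
\item[\textnormal{(ii)}] There is a smooth function $w$ on $N$ with $|w|\leq C\eta^2$ and
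\begin{equation}\label{robust}
\Delta w\geq c\big(|\nabla^2w|+|dw|/\rho\big).
\end{equation}
On each neck $w=\eta^2v+\textnormal{constant}$. On the base $\Delta w\leq C\mu$, with $\Delta w\geq c\mu$ where $\rho\leq20$, and $w=0$ where $\rho\geq30$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Flattening changes the phase by $O(\eta^{2m})$. The graph of $dh$ over $P_z$ has phase $\theta(P_z)+\Theta(\nabla^2h)$, where $\Theta(A)=\operatorname{tr}\arctan A$. Now $\Theta(\nabla^2u_z^\pm)=0$, and $\Theta(A+A')-\Theta(A)-\Theta(A')=O(|A||A'|)$. So adding the two potentials causes an error at most
\[
C(\eta/\rho)^m\big(\eta/\max(\rho,\ell)\big)^m\leq C(\eta/\ell)^{m-1/2}\mu.
\]
The operation $\flat$ causes an error $O((\eta/\ell)^{m-1})$, in a region where $\mu$ is bounded below. On the annulus $\frac12\leq|x-z|\leq1$ the leading terms of $u_z^\pm$ cancel up to $O(\eta^m\ell)$, so the outer cut-off causes an error $O(\eta^{m+3/4})$. Each of these is $O(\eta^{1/4}\mu)$, and derivatives are estimated in the same way.

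(ii) Choose a smooth $\psi$ on $(0,\infty)$ such that $r^{m-1}\psi'$ has negative derivative on $(0,30)$, with $\psi=-r^{3/2-m}+\text{constant}$ for $r\leq20$, $\psi=-e^{-1/(30-r)}$ just below $30$, and $\psi=0$ for $r\geq30$. As a radial function on $\BR^m$ it satisfies $\Delta\psi\geq c(|\psi''|+|\psi'|/r)$. This inequality survives in the nearly flat metric of $\Lambda$.

Let $w_y=\eta^{m+1/2}\psi(\rho_y)$. Then $w_y^\flat$ extends over the neck at $y$ as $\eta^2v+\text{constant}$, and over the other necks as a constant. Put $w=\sum_yw_y^\flat$. Only boundedly many terms are nonzero at any point, so $|w|\leq C\eta^2$. Inequality (\ref{robust}) holds on the necks by Lemma \ref{vlem}, and term by term on the part $\rho\geq20$ of the base.

On the rest of the base each term satisfies $|\nabla^2w_y|+|dw_y|/\rho\leq C\mu$. In the metric of $\Lambda$ every $\Delta w_y$ is nonnegative, and the nearest neck point contributes at least $c\mu$. These two constants do not depend on $R_1$. Applying $\flat$ and passing to the metric of $N$ changes the Laplacian by at most $(CR_1^{-m}+o(1))\mu$ as $\eta\to0$. This proves (ii).
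\end{proof}

\subsect{Making the phase small}

\begin{thm}\label{lower}
For every flat-ended $\Lambda$ and every $\ep>0$, there is a flat-ended Lagrangian with the same completion and with $|\theta|\leq\ep$.
\end{thm}

\begin{proof}
Suppose $\theta_{\max}=\max\theta>\ep$. We shall lower the maximum by an amount depending only on $\ep$ and $m$, creating no new value of $\theta$ below $-\ep$.

Let $\mathcal L$ consist of the unitary images of two fixed necks, one of each sign. Dilate $\Lambda$, let $Z$ be a maximal $10$-separated subset of the compact set $\{\theta\geq\theta_{\max}-\ep/4\}$, and form $N$ with $P_z=T_z\Lambda$. On the second end of each model neck, subtract from $v$ a small fixed multiple of $(1-\chi(r/R_1))r^2$. Let $w'$ be the resulting modification of $w$. On the necks we now have $\Delta w'\geq c$ and $|\nabla^2w'|+|dw'|/\rho\leq C$.

Consider $\Gamma(c_1dw')$, where first $c_1>0$ and then $\eta$ are chosen small in terms of $\ep$. By (\ref{phase}) and Proposition \ref{barrier}, its phase is at most
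\[
\begin{cases}
\theta_{\max}-cc_1+Cc_1^2&\text{on the necks},\\
\theta_{\max}-(cc_1-Cc_1^2-C\eta^{1/4})\mu&\text{on the base where }\rho\leq20,\\
\theta_{\max}-\ep/4+C\eta^{m+1/2}&\text{elsewhere}.
\end{cases}
\]
So it is at most $\theta_{\max}-2\tau$, for some $\tau>0$ depending only on $\ep$ and $m$. Wherever anything has changed, the new phase is at least $\theta_{\max}-\ep/2>0$.

After blowing down, each new end converges smoothly to a plane. Cut it off far out, to make it exactly a plane $P$, with an arbitrarily small change of phase. Then apply Lemma \ref{turn} to the path $e^{-is\theta(P)/m}P$. We obtain a flat-ended Lagrangian with $\theta\leq\theta_{\max}-\tau$, and with no new values below $-\ep$.

After finitely many repetitions $\theta\leq\ep$. The complex conjugate procedure then raises the minimum to $-\ep$, creating no values above $\ep$.
\end{proof}

\sect{AC SL $m$-folds of prescribed topology}\label{s6}

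Let $\mathcal S=\mathrm{SU}(m)/\mathrm{SO}(m)$ be the space of SL planes. We say that $\mathcal Q\subset\mathcal S$ \emph{surrounds} $P\in\mathcal S$ if $(P,Q)$ is positive for some $Q\in\mathcal Q$ and negative for some other $Q\in\mathcal Q$. This is an open condition on $P$.

\begin{prop}\label{solve}
Suppose $\mathcal Q$ surrounds every plane in a compact set $\mathcal K\subset\mathcal S$, and let $\ep'>0$. Then there is $\ep>0$ with the following property. If $\Lambda$ is flat-ended and all its graded tangent planes are within $\ep$ of $\mathcal K$, there is an AC SL $m$-fold $L$ with $\hat L=\hat\Lambda$, each of whose ends is parallel to an end of $\Lambda$ or to a member of $\mathcal Q$. Every tangent plane of $\Lambda$ is within $\ep'$ of a tangent plane of $L$.
\end{prop}

\begin{proof}
By compactness there is a compact family $\mathcal L$ which contains, for each $P\in\mathcal K$, necks of both signs with first end over $P$ and second end over a member of $\mathcal Q$. Take $\eta$ small and $\ep=\eta^{2m}$. Dilate $\Lambda$, let $Z$ be a maximal $10$-separated subset of its compact part, and form $N$ as in \S\ref{array} with $P_z\in\mathcal K$. Then $\sin\theta_N$ is supported in the part $\rho\leq20$ of the base, where it is $O(\eta^{1/4}\mu)$.

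For a function $f$ on $N$, let $|f|_\rho$ be $\eta^{-2}$ times its $C^{2,1/2}$-norm, with each derivative weighted by $\rho$. As $\rho\geq\eta$, this norm controls $|df|/\rho$ and $|\nabla^2f|$. For $|h|_\rho\leq\delta$, let $-\mathcal D_h$ be the linearization of $f\mapsto*\ImO|_{\Gamma(df)}$, averaged over the segment from $0$ to $h$. The SL equation for $\Gamma(df)$ is then $\mathcal D_ff=\sin\theta_N$, and
\[
\mathcal D_hf=\Delta f+a\cdot\nabla^2f+\rho^{-1}b\cdot df,
\]
where $a,b=O(\delta+\eta^{1/4})$ in the scaled H\"older norm. Far out on the flat ends $b=0$.

Fix $\delta$ small. By (\ref{robust}) we have $\mathcal D_hw\geq\frac12\Delta w\geq0$, and so
\[
|\sin\theta_N|\leq C\eta^{1/4}\,\mathcal D_hw\quad\text{on }N.
\]
Solve $\mathcal D_hf=\sin\theta_N$ on an exhaustion of $N$ by compact domains, with zero boundary values. The maximum principle gives $|f|\leq C\eta^{1/4}(w-\inf w)\leq C\eta^{9/4}$. Far out on every end $r^{-1/2}$ is a supersolution, so there we also have $|f|\leq C'r^{-1/2}$, with $C'$ depending on $N$ but not on $h$. In the limit we obtain the unique solution $f_h$ which tends to zero at infinity. Since $\rho^2\mu\leq\eta^2$, Schauder estimates give $|f_h|_\rho\leq C\eta^{1/4}\leq\delta$.

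The set $\{|h|_\rho\leq\delta\}$ is convex, and compact in $C^2_{\rm loc}$. By uniqueness, $h\mapsto f_h$ is continuous in that topology. The Schauder--Tychonoff theorem gives a fixed point $f$, and $L=\Gamma(df)$ is SL. By Lemma \ref{reg} at scale $r$ and the remark after (\ref{end}), $L$ is AC with the same asymptotic planes as $N$. On the base, at distance at least $2$ from $Z$, its tangent planes are within $O(\eta)$ of those of $\Lambda$. As $\Lambda$ is nearly flat, this proves the last assertion.
\end{proof}

In the compact setting only three directions will be available for the ends. Fix SL planes $\Pi_0,\Pi_+,\Pi_-$ such that $(\Pi_0,\Pi_+)$ is positive and $(\Pi_0,\Pi_-)$ is negative. Call an AC SL $m$-fold \emph{adapted} if each end is parallel to one of them. Let $\mathcal T\subset\mathcal S$ be the set of tangent planes of adapted AC SL $m$-folds with completion $S^m$. It contains $\Pi_0$ and $\Pi_\pm$.

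\begin{lem}\label{ends}
Suppose each end of an AC SL $m$-fold $L$ is parallel to a member of $\mathcal T$. Then there is an adapted $L'$ with $\hat L'=\hat L$. We may require $L'$ to have a tangent plane arbitrarily close to a given tangent plane of $L$.
\end{lem}

\begin{proof}
For the end $\Pi_i+b_i$, choose an adapted $L_i$ with completion $S^m$ and with tangent plane $\Pi_i$ at some point. Translate that point to $tb_i$, and glue $tL$ to the $L_i$ using Lemma \ref{glue} with $q'=q$. Extend $*V$ over $L_i$ as a closed form of size $O(t^m)$, which outside a compact set is $-t^mq_i\nu$ on one end and zero on the others. Here $\nu$ is the radial form used in that lemma.

Theorem \ref{exist} applies with a single block of scale $t$, and $\|\alpha\|$ can be made as small as we like. Since $\alpha\in L^2$, Lemma \ref{reg} at scale $r$ gives $|\nabla^k\alpha|=O(r^{-m/2-k})$ on the ends. Hence $L'=\Gamma(\alpha)$ is AC and adapted.
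\end{proof}

\begin{lem}\label{dense}
The set $\mathcal T$ is dense in $\mathcal S$, and so surrounds every SL plane.
\end{lem}

\begin{proof}
Give $\mathcal S$ its invariant metric, and let $\mathcal K_r$ be the closed ball of radius $r$ about $\Pi_0$. Suppose $\mathcal T$ is not dense, and let $r\geq0$ be the largest number with $\mathcal K_r\subset\overline{\mathcal T}$.

We claim $\mathcal T$ surrounds each $P\in\mathcal K_r$. For $P=\Pi_0$ we use $\Pi_\pm$. Otherwise, identify $T_P\mathcal S$ with the trace-free symmetric endomorphisms of $P$, and let $A\neq0$ point along a shortest geodesic to $\Pi_0$. For a unit vector $e\in P$ put $B_e=m\,e\otimes e-I$. For small $s>0$ the pair $(P,e^{isB_e}P)$ is positive, with angles $(\pi-(m-1)s,s,\dots,s)$, and $(P,e^{-isB_e}P)$ is negative. As $A$ is trace-free, $\langle A,B_e\rangle=m\langle Ae,e\rangle$ takes both signs. So the open ball of radius $r$ surrounds $P$. Since $\mathcal T$ is dense in this ball, the claim follows.

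By compactness $\mathcal T$ surrounds every plane of $\mathcal K_{r'}$, for some $r'>r$. Given $Q\in\mathcal K_{r'}$, apply Lemma \ref{turn} to the plane $Q$ and a shortest geodesic from $Q$ to $\Pi_0$. To the result apply Proposition \ref{solve}, with $\mathcal K=\mathcal K_{r'}$ and $\mathcal Q=\mathcal T$, and then Lemma \ref{ends}. We get adapted AC SL $m$-folds with completion $S^m$ and with tangent planes arbitrarily close to $Q$. Thus $\mathcal K_{r'}\subset\overline{\mathcal T}$, a contradiction.
\end{proof}

\begin{thm}\label{AC}
Let $Y$ be a closed oriented $m$-manifold with $TY\otimes\BC$ trivial. Then $Y$ is the completion of an AC SL $m$-fold in $\BC^m$, each of whose ends is parallel to $\Pi_0$, $\Pi_+$ or $\Pi_-$.
\end{thm}

\begin{proof}
Theorem \ref{GL} gives a graded Lagrangian immersion of $Y$. Theorem \ref{lower} turns it into a flat-ended Lagrangian with completion $Y$ and arbitrarily small phase. By Lemma \ref{dense} we may apply Proposition \ref{solve} with $\mathcal K=\mathcal S$ and $\mathcal Q=\mathcal T$. Before doing so, we use Lemma \ref{turn} along paths in $\mathcal S$ to make all the flat ends parallel to $\Pi_0$. Lemma \ref{ends} completes the proof.
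\end{proof}

\sect{SL spheres in the Fermat hypersurface}\label{s7}

Put $d=m+2$, and let
\[
M_0=\{z_1^d+\dots+z_{m+1}^d=z_0^d\}\subset\BC\BP^{m+1}.
\]
Its Ricci-flat metric in the hyperplane class is invariant under linear automorphisms and complex conjugation. We choose $\Omega_0$ real on the real locus, which is then SL.

Let $S$ be the component of $\{x\in\BR^{d}:|x|=1,\ \sum_{j\geq1}x_j^d=x_0^d\}$ containing the points $y_j=(e_0+e_j)/\sqrt2$, for $1\leq j\leq m+1$. Let $\iota:S\to M_0$ be the projection. If $d$ is even, $S$ is the convex hypersurface $\sum(x_j/x_0)^d=1$. If $d$ is odd, the cone on $S$ projects along $(-1,1,\dots,1)$ diffeomorphically to a punctured hyperplane. In both cases $S$ is a standard sphere, and $\{x_a>x_b\}$ is a hemisphere for distinct $a,b\geq1$. Put $y_j'=(e_0-e_j)/\sqrt2$ if $d$ is even, and $y_j'=-y_j$ if $d$ is odd. We call the points $y_j,y_j'$ the \emph{roots}.

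Let $(\phi_1,\dots,\phi_m)=(3,1,\dots,1)\pi/d$, so that $\sum\phi_j=\pi$. Define an automorphism of $M_0$ by
\[
T[z_0,z_1,\dots,z_m,z_{m+1}]=[z_{m+1},e^{-i\phi_1}z_1,\dots,e^{-i\phi_m}z_m,z_0].
\]
It fixes $p=\iota(y_{m+1})$ and $\iota(y_{m+1}')$. At these points we use the coordinates $z_j/z_0$, $1\leq j\leq m$. By symmetry the metric there is a multiple of the standard one, and $dT=\pm\diag(e^{-i\phi_j})$, with the sign $+$ at $p$. Hence $T^*\Omega_0=-\Omega_0$.

Let $\mathcal G$ be the finite group generated by $T$ and the permutations of $z_1,\dots,z_{m+1}$. For $g\in\mathcal G$ the immersed sphere $S_g=g\circ\iota$ is SL, when oriented by $\operatorname{Re}\Omega_0$. A \emph{joint} from $S_g$ to $S_h$ is a root on each, with the same image, at which the tangent planes form a positive or a negative pair.

Draw an arrow $g\to h$ whenever $h=g\pi T\pi'$ for permutations $\pi,\pi'$. Each arrow gives two positive joints from $S_g$ to $S_h$, which use different roots on $S_g$ and different roots on $S_h$. Every root of every $S_g$ is the start of one such joint and the end of another. The elements $\pi T\pi'$ generate the finite group $\mathcal G$, so any two vertices are joined by a directed walk.

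We now deform $M_0$. Let $\sigma$ be a small pair consisting of a homogeneous polynomial of degree $d$, to be added to the equation, and a real number $\varphi$. Give the deformed hypersurface its Ricci-flat metric in the hyperplane class, and $e^{i\varphi}$ times its normalized residue form. By Moser's argument we may regard these as Calabi--Yau structures $M_\sigma=(M_0,J_\sigma,\omega,\Omega_\sigma)$, smooth in $\sigma$, with $\omega$ fixed. Each $S_g$ is Lagrangian in $M_\sigma$, with phase $O(|\sigma|)$. Its \emph{charge} is
\[
q_\sigma(g)=\int_{S_g}\operatorname{Im}\Omega_\sigma.
\]
The charge of a walk is the sum of the charges of its vertices, omitting the first. We write $\dot q$ for the derivative of $q_\sigma$ at $\sigma=0$ in a direction $\xi$.

\begin{lem}\label{cycles}
There are a direction $\xi$ and closed directed walks $W_\pm$ based at $1\in\mathcal G$ with $\dot q(W_+)>0>\dot q(W_-)$.
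\end{lem}

\begin{proof}
Let $I_j(s)$ be the period over $S$ of the residue form, when $sz_0^{d-j}z_1^j$ is added to the right side of the equation. Put $k=1$ for $d$ odd and $k=2$ for $d$ even. For small real $s$ consider the affine equation
\[
x_2^d+\dots+x_{m+1}^d=1-x_1^d+sx_1^2(1-x_1^k).
\]
Integrating first over $x_2,\dots,x_{m+1}$ and using homogeneity, its period is a nonzero constant times
\[
\int|1-x^d|^{-2/d}\Big(1+s\,\frac{x^2(1-x^k)}{1-x^d}\Big)^{-2/d}dx.
\]
The range is $\BR$ for $d$ odd and $[-1,1]$ for $d$ even. The fraction is bounded and nonnegative, so the derivative at $s=0$ is nonzero. Hence $I_j'(0)\neq0$ for $j=2$ or $j=2+k$, and in either case $0<j<d$.

Let $\tau$ be the transposition $(12)$, and $X=T^{-1}\tau T\tau$. This automorphism multiplies $z_1$ by $\zeta=e^{2\pi i/d}$ and $z_2$ by $\zeta^{-1}$, and it commutes with $T$. The period over $S_X$ is $I_j(\zeta^js)$. So for a suitable complex direction of $s$ we have $\dot q(X)\neq\dot q(1)$. Changing the $\varphi$-component of $\xi$ adds the same arbitrary constant to every $\dot q(g)$.

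It is now enough to find two closed directed walks at $1$ on which $\dot q$ has different averages. If there were none, we could arrange that all such walks have $\dot q=0$. There would then be a function $h$ on $\mathcal G$ with $h(g')=h(g)+\dot q(g)$ for every arrow $g\to g'$. The arrows $g\to gT$ and $g\to gTX$ show that $h$ is invariant under right multiplication by $X$. But then
\[
\dot q(X)=h(XT)-h(X)=h(T)-h(1)=\dot q(1),
\]
a contradiction.
\end{proof}

A periodic sequence with positive sum over a period has a starting point from which all partial sums are positive: start just after the last minimum of the partial sums. Apply this to $\dot q$, read backwards along $W_+$, and to $-\dot q$ along $W_-$. We find a constant $K_0$ and a small open truncated cone $\mathcal C$ about $\xi$, such that for $\sigma\in\mathcal C$:
\begin{itemize}
\item[(C1)] $|q_\sigma(g)|\leq K_0|\sigma|$ for all $g$, and $q_\sigma(W_+)>0>q_\sigma(W_-)$;
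\item[(C2)] there is a \emph{terminal position} on $W_+$ such that every nonempty walk round $W_+$ ending there has charge at least $|\sigma|/K_0$. Likewise there is one on the reverse of $W_-$, with all charges at most $-|\sigma|/K_0$.
\end{itemize}
Call $\sigma\in\mathcal C$ \emph{irrational} if $q_\sigma(W_+)/q_\sigma(W_-)\notin\mathbb Q$. The periods of $\Omega_\sigma$ over $W_+$ and $W_-$ are linearly independent over $\BR$, so this ratio is strictly monotone in $\varphi$. For a given hypersurface, all but countably many of the allowed values of $\varphi$ therefore make $\sigma$ irrational.

\sect{Chains of spheres}\label{s8}

\begin{definition}
A \emph{chain} is a sequence of spheres $S_{g_n}$, indexed by $n\in\BZ$ or by $n\leq n_*$, with a joint from each sphere to the next and a number $F_n\neq0$ having the sign of the $n$th joint. The two joints on a sphere must use different roots. A \emph{flux sequence} for $\sigma$ is a sequence with
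\begin{equation}\label{rec}
\Phi_{n-1}-\Phi_n=q_\sigma(g_n),
\end{equation}
where $\Phi_{n_*}=0$ if the chain terminates.
\end{definition}

As each arrow gives two joints, every directed walk underlies a chain with positive joints, and every reversed walk underlies one with negative joints. The \emph{model} of a chain is the Lagrangian obtained by gluing a Lawlor neck of flux $F_n$ at the $n$th joint, as in \S\ref{s4}, with $t=t_n=|F_n|^{1/m}$. We make the gluing depend only on the joint and on $F_n$. The collars are the annuli $r_0\leq r\leq2r_0$ in the sheets. Each neck is a block of scale $t_n$, and the rest of each sphere is a block with the smaller of the scales of its necks.

\begin{prop}\label{chain}
We can fix $R$ and small constants $\ep_0,\delta_0,\delta>0$ so that the following holds. Let $\sigma\in\mathcal C$, and suppose a chain and a flux sequence satisfy
\[
|\sigma|/K_0\leq|F_n|\leq\ep_0,\qquad|\Phi_n-F_n|\leq\delta_0|F_n|
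\]
at every joint. Then there is a unique exact form $\alpha$ on the model with $\|\alpha\|\leq\delta$, whose graph is SL in $M_\sigma$ with flux $\Phi_n$ through the $n$th neck. It satisfies $\|\alpha\|\leq\delta/2$.
\end{prop}

\begin{proof}
By (C1) and (\ref{rec}), $|\Phi_n-\Phi_{n'}|\leq K_0^2|n-n'||F_{n'}|$. This gives (c) of Definition \ref{div}, and the other conditions are clear. The constants depend only on $M_0$ and $K_0$, and they determine $\delta$. The sheets at the $n$th joint have phase $O(|\sigma|)=O(t_n^m)$. So Lemma \ref{glue} gives $V$ near each neck, with corrected flux $\Phi_n$. Equation (\ref{rec}) is the condition (\ref{bal}) for extending $V$ over the spheres. Taking $R$ large and then $\delta_0,\ep_0$ small, we apply Theorem \ref{exist}.
\end{proof}

\begin{definition}\label{ce}
Fix a large constant $K_1$. A connected SL $m$-fold $N$ in $M_\sigma$ is \emph{chain-ended} if, outside a compact set, it consists of finitely many ends of the following form. Each is the graph of an exact form with $\|\alpha\|<\delta$ over the half $n\geq n_0$ of the model of a doubly infinite chain. This chain has constant $F_n=F$, with $K_1|\sigma|\leq|F|\leq\ep_0/2$, and $g_n=1$ for infinitely many $n>0$. The fluxes of the end belong to a flux sequence with $\sup_{n\in\BZ}|\Phi_n-F|<\delta_0|F|$. The \emph{completion} $\hat N$ is obtained by cutting each end along a collar and attaching a standard disc.
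\end{definition}

The bounds on $\alpha$ and $\Phi_n$ are strict. So an SL $m$-fold which is uniformly $C^3$-close to $N$ on the ends is also chain-ended.

\begin{thm}\label{close}
Let $\sigma\in\mathcal C$ be irrational, and let $N$ be chain-ended in $M_\sigma$. Then $\hat N$ has SL immersions in $M_\sigma$ with phases arbitrarily close to $0$.
\end{thm}

\begin{proof}
We first build terminating chains which agree with a given end for a long time. Suppose the end has $F>0$; for $F<0$ use reversed walks and exchange $W_+$ and $W_-$. Choose $n_j\to\infty$ with $g_{n_j}=1$, and write $\Phi=\Phi_{n_j}$ and $a_\pm=q_\sigma(W_\pm)$. Let $W_0$ be the nonempty initial part of $W_+$ which stops at the terminal position, and let $s_0$ be its charge. Define
\[
s_{i+1}=\begin{cases}s_i+a_+&\text{if }s_i<\Phi,\\ s_i+a_-&\text{if }s_i\geq\Phi.\end{cases}
\]
This sequence increases until it enters $[\Phi+a_-,\Phi+a_+)$, and is then an orbit of an irrational rotation of that interval. So $|s_l-\Phi|<1/j$ for some $l$.

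Keep the chain up to the sphere $n_j$. Continue it by the $l$ walks $W_\pm$ just chosen, in the opposite order, and then by $W_0$. Let $\Phi_n'$ be the flux sequence of this terminating chain. For $n\leq n_j$ we have $|\Phi_n'-\Phi_n|<1/j$. At the new joints put $F_n=\Phi_n'$. Each of these numbers is at most $\Phi+C|\sigma|$, and is either a charge as in (C2) or at least $\Phi-C|\sigma|$. For $K_1$ large they therefore lie in $[|\sigma|/K_0,\ep_0]$. For large $j$, Proposition \ref{chain} gives an SL graph $\Gamma(\alpha_j)$ over the new model.

Let $\alpha$ define the end of $N$, and put $k_j=\lfloor n_j/2\rfloor$. We claim that $\alpha_j-\alpha\to0$ smoothly on a collar of the $k_j$th neck. Shift indices by $k_j$. Any subsequence has a further subsequence along which the spheres, joints and fluxes converge, and $\alpha$ and $\alpha_j$ converge locally smoothly. The two limits are SL graphs over the same doubly infinite model, with the same fluxes and with norms at most $\delta$. They coincide by Proposition \ref{chain}, which proves the claim.

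On each end, interpolate between the primitives of $\alpha$ and $\alpha_j$ across this collar. We obtain closed Lagrangians $N_j$. Each is the connected sum of $\hat N$ with standard spheres, and so is diffeomorphic to $\hat N$. As $\sigma$ and $N$ are fixed, the $N_j$ have divisions with all scales $1$, blocks of bounded volume, and constants independent of $j$.

The form $\operatorname{Im}\Omega_\sigma|_{N_j}$ is supported on one collar for each end, and tends smoothly to zero. Choose small $\varphi_j$ so that $\psi_j=\operatorname{Im}(e^{-i\varphi_j}\Omega_\sigma)|_{N_j}$ has integral zero. Then $\varphi_j\operatorname{vol}(N_j)\to0$, so $\psi_j\to0$ in both $C^1$ and $L^1$. Lemma \ref{move} gives $\psi_j=d*V_j$ with $\|V_j\|_*\to0$. For large $j$, Theorem \ref{exist} deforms $N_j$ to an SL $m$-fold of phase $\varphi_j$.
\end{proof}

\sect{The main result}\label{s9}

It remains to find chain-ended SL $m$-folds which can be moved freely near a point, so that they match the ends in Theorem \ref{AC}.

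\begin{prop}\label{hubs}
For all sufficiently small $\sigma\in\mathcal C$ there are a point $p'\in M_\sigma$ and three smooth families $H^\nu_u$, $\nu\in\{0,+,-\}$, of chain-ended SL $m$-folds with completion $S^m$, parametrized by $u$ in an open ball of $\BR^m$, with the following properties. For each $\nu$, the map $(u,x)\mapsto H^\nu_u(x)$ is a local diffeomorphism at some $(u_\nu,x_\nu)$ with image $p'$. The tangent planes $\Pi_\nu$ at these points make $(\Pi_0,\Pi_+)$ positive and $(\Pi_0,\Pi_-)$ negative.
\end{prop}

\begin{proof}
We shall attach several chains to the sphere $S_1$ near $p$, and move $S_1$ by varying the fluxes into them. We choose a small $F>0$, then a small $t>0$, and finally we require $|\sigma|\leq t^{m+1}$.

\emph{Step 1: chains which cross $S_1$ near $p$.} Let $g=\pi T^{\pm1}\pi^{-1}$, where $\pi$ permutes $1,\dots,m$. The sphere $S_g$ passes through $p$ with tangent plane $\diag(e^{i\psi_j})\BR^m$, where $(\psi_j)$ is a permutation of $\mp(\phi_j)$. Its joint from $S_1$ has sign $\pm$. Choose distinct $a,b\leq m$.

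Form a doubly infinite chain with all $F_n=F$, which enters $S_g$ at $y_a$ and leaves it at $y_b$. In both directions, continue to the vertex $1$ by a walk of bounded length, and then along copies of $W_\pm$. By (C1) we can choose these copies one at a time so that there is a flux sequence with $\Phi_n=F+O(|\sigma|)$ for all $n$. Proposition \ref{chain} gives a chain-ended SL $m$-fold. By Lemma \ref{green}, near $y_{m+1}\in S_g$ it is the graph of
\[
F\,d(G_{y_b}-G_{y_a})+o(F).
\]

We may compute the Green's functions in the metric at $\sigma=0$, for which the transposition $(ab)$ is an isometry. The function $G_{y_b}-G_{y_a}$ is odd under it, and so is positive on the hemisphere $\{x_b>x_a\}$ by the maximum principle. The point $y_{m+1}$ lies on the boundary of this hemisphere. By the Hopf lemma the gradient there is $\lambda(e_b-e_a)$, with $\lambda>0$. It follows that our SL $m$-fold crosses $S_1$, with sign $\pm$, at a point with coordinates $Fv+o(F)$, where
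\[
v=\lambda\Big(\frac{e_a}{\sin\psi_a}-\frac{e_b}{\sin\psi_b}\Big)\in\BR^m.
\]

For either sign these vectors span $\BR^m$. Indeed, the choices with $\psi_a=\psi_b$ span the hyperplane $\sum x_j=0$. The other choices lie outside it, as $\sin(3\pi/d)\neq\sin(\pi/d)$. Exchanging $a$ and $b$ replaces $v$ by $-v$.

Choose $2m$ positive crossings with vectors $\pm v_1,\dots,\pm v_m$, where the $v_j$ form a basis. Choose two negative crossings with vectors $\pm v_0$. For these two we use a fixed multiple of $F$, so that all $2m+2$ vectors are distinct. Call the crossing points $x_i\in S_1$. Put $c_i=1$ at the positive crossings and $c_i=-m$ at the negative ones.

As $x\to p$, the covector $dG_x(p)$ is asymptotic to a constant multiple of $x/|x|^m$. Hence $\sum c_i\,dG_{x_i}(p)=o(F^{1-m})$. Let $\mathcal E\cong\BR^m$ be the space of vectors $(u_i)$ which take opposite values on each positive pair and vanish on the negative pair. The map $u\mapsto F^{m-1}\sum u_i\,dG_{x_i}(p)$ converges to an isomorphism $\mathcal E\to T_p^*S_1$. Fix $F$ small. After adding a small element of $\mathcal E$ to $c$, which preserves the signs, we have
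\[
\sum c_i=0,\qquad\sum c_i\,dG_{x_i}(p)=0.
\]

\emph{Step 2: moving $S_1$.} At each $x_i$, join $S_1$ to the corresponding chain by a Lawlor neck of flux $t^mc_i$. For $u\in\mathcal E$ prescribe the corrected fluxes
\[
\Phi_i=t^m(c_i+u_i)-q_\sigma(1)/(2m+2).
\]
These satisfy (\ref{bal}), so $V$ extends over $S_1$, and it extends over the chains by Lemma \ref{move}. Use the collars of the chains, and give every block scale $t$. The chains depend on $\sigma$, but their geometry is bounded in terms of $F$ alone. So there is $u_*>0$ such that, for small $t$ and $|\sigma|\leq t^{m+1}$, Theorem \ref{exist} gives a smooth family $H^0_u=\Gamma(\alpha_u)$ for $|u|\leq u_*$.

On the ends, $\alpha_u\to0$ uniformly in $C^3$ as $t\to0$, by Lemma \ref{reg}. Thus $H^0_u$ is chain-ended, with completion $S^m$. By Lemma \ref{green},
\[
t^{-m}\alpha_u(p)=\sum u_i\,dG_{x_i}(p)+o(1),
\]
uniformly in $u$. Fix $t$ small. Then for every $x\in S_1$ near enough to $p$, the map $u\mapsto\alpha_u(x)$ has degree $\pm1$ about $0$. So the points $H^0_u(x)$, for these $x$ and $|u|<u_*$, fill a neighbourhood of $p$ in $M_\sigma$. The tangent planes at these points are as close as we like to $T_pS_1$.

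\emph{Step 3.} Repeat the construction with $S_T$ and $S_{T^{-1}}$ in place of $S_1$, multiplying $g$ on the left by $T^{\pm1}$. This gives families $H^\pm_u$ which also fill neighbourhoods of $p$. By Sard's theorem we can choose a common regular value $p'$ in the three neighbourhoods. The signs of $(\Pi_0,\Pi_\pm)$ are those of the joints from $S_1$ to $S_{T^{\pm1}}$.
\end{proof}

\begin{thm}\label{main}
Let $m\geq3$. There is a nonempty open set $\mathcal U_m$ of smooth hypersurfaces of degree $m+2$ in $\BC\BP^{m+1}$, with the Fermat hypersurface in its closure, such that the following holds. Give $M\in\mathcal U_m$ its Ricci-flat K\"ahler metric in the hyperplane class. Then every closed oriented $m$-manifold $Y$ with $TY\otimes\BC$ trivial has a special Lagrangian immersion in $M$.

Moreover there is an open interval, depending only on $M$ and its holomorphic volume form, in which the phases of the SL immersions of each such $Y$ are dense.
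\end{thm}

\begin{proof}
Shrink $\mathcal C$ so that Proposition \ref{hubs} holds throughout it, and let $\mathcal U_m$ be the set of hypersurfaces underlying the $M_\sigma$ with $\sigma\in\mathcal C$. Fix an irrational $\sigma\in\mathcal C$. Take $p'$, $H^\nu_u$ and $\Pi_\nu$ from Proposition \ref{hubs}, and identify $T_{p'}M_\sigma$ with $\BC^m$. None of this depends on $Y$.

By Theorem \ref{AC} there is an AC SL $m$-fold $L$ with $\hat L=Y$, whose $i$th end is asymptotic to $\Pi_\nu+b_i$ for some $\nu=\nu(i)$. Since $(u,x)\mapsto H^\nu_u(x)$ is a local diffeomorphism at $(u_\nu,x_\nu)$, there is a vector $\dot u_i$ along which its derivative equals $b_i$ modulo $\Pi_\nu$. A ball about $x_\nu$ in $H^\nu_{u_\nu+t\dot u_i}$ is then a sheet for the $i$th end, in the sense of \S\ref{s4}. Here $t$ is a new small parameter.

Take a separate copy of $H^\nu_{u_\nu+t\dot u_i}$ for each end, and glue $tL$ to these copies. Lemma \ref{glue}, with $q'=q$, and Lemma \ref{move} provide $V$. We use the collars of the chains, and give all blocks scale $t$. For $R$ large and $t$ small, Theorem \ref{exist} gives an SL $m$-fold $N$. By Lemma \ref{reg} it is chain-ended, and
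\[
\hat N=\hat L\,\#\,S^m\,\#\cdots\#\,S^m=Y.
\]
Theorem \ref{close} now gives SL immersions of $Y$ in $M_\sigma$, with phases arbitrarily close to $0$ for $\Omega_\sigma$. For a fixed $M\in\mathcal U_m$, the values of $\varphi$ for which $\sigma$ lies in $\mathcal C$ and is irrational are dense in an open interval. This proves the last assertion.
\end{proof}

\sect{Some applications}\label{s10}

The hypothesis of Theorem \ref{main} is necessary in many cases, and we then obtain a classification.

\begin{thm}\label{iff}
Let $M\in\mathcal U_m$, and let $Y$ be a closed oriented $m$-manifold. Suppose $m\leq4$, or $H_1(Y,\BZ)$ is torsion-free. Then the following are equivalent:
\begin{itemize}
\item[\textnormal{(i)}] $Y$ has a special Lagrangian immersion in $M$, of some phase;
\item[\textnormal{(ii)}] $Y$ has a Lagrangian immersion in $M$;
\item[\textnormal{(iii)}] $TY\otimes\BC$ is trivial.
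\end{itemize}
\end{thm}

\begin{proof}
By Theorem \ref{main} we need only show that (ii) implies (iii). For a Lagrangian immersion $f$ we have $TY\otimes\BC\cong f^*TM$, and $f^*c_1(\mathcal O(1))$ is a torsion class. As smooth bundles,
\[
TM\oplus\mathcal O(d)\oplus\mathcal O\cong\mathcal O(1)^{\oplus d}.
\]
If $H_1(Y,\BZ)$ is torsion-free, so is $H^2(Y,\BZ)$, and $f^*\mathcal O(1)$ is trivial. Then $f^*TM$ is stably trivial, and hence trivial, as its complex rank is $\dim Y$. If $m\leq4$, the bundle is determined by $c_1$ and $c_2$. The first vanishes, and the second is a torsion element of $H^4(Y,\BZ)$, which is $0$ or $\BZ$.
\end{proof}

\begin{eg}
Homotopy spheres are stably parallelizable \cite{KM}. So each $M\in\mathcal U_m$ contains immersed SL copies of all homotopy $m$-spheres, including the exotic ones. There are infinitely many copies of each, since their phases are dense in an interval. All of them are rigid.
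\end{eg}

\begin{eg}
For $m\geq4$, every finitely presented group is the fundamental group of a closed stably parallelizable $m$-manifold, namely the boundary of a regular neighbourhood of a 2-complex in $\BR^{m+1}$. All these groups therefore occur for immersed SL $m$-folds in any one $M\in\mathcal U_m$.
\end{eg}

\begin{eg}
For a closed oriented 4-manifold, $TY\otimes\BC$ is trivial exactly when $p_1(Y)=0$. Thus $Y$ has an SL immersion in a sextic $M\in\mathcal U_4$ if and only if its signature is zero.
\end{eg}

\begin{eg}
Closed oriented 3-manifolds are parallelizable. So a single quintic $M\in\mathcal U_3$ contains immersed SL copies of all of them. In particular, on an open set of quintics, the immersed SL rational homology spheres, which are the kind of object counted in \cite{Jcount}, include every diffeomorphism type.
\end{eg}

\renewcommand\refname{\normalfont\textsc{References}}
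\begin{thebibliography}{99}\small
\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{BDLR} I. Brunner, M. R. Douglas, A. Lawrence and C. R\"omelsberger, \emph{D-branes on the quintic}, J. High Energy Phys. 08 (2000), 015.
\bibitem{Bry} R. L. Bryant, \emph{Some examples of special Lagrangian tori}, arXiv:math/9902076.
\bibitem{But} A. Butscher, \emph{Regularizing a singular special Lagrangian variety}, Comm. Anal. Geom. 12 (2004).
\bibitem{Chan} Y.-M. Chan, \emph{Simultaneous desingularizations of Calabi--Yau and special Lagrangian 3-folds with conical singularities}, arXiv preprint, June 2006.
\bibitem{CLL} S.-K. Chiu, Y. Li and Y.-S. Lin, \emph{From tropical curves to special Lagrangians}, arXiv:2509.04843.
\bibitem{CL} S.-K. Chiu and Y.-S. Lin, \emph{Special Lagrangian submanifolds in K3-fibered Calabi--Yau 3-folds}, arXiv:2410.17662.
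\bibitem{CPS} S.-K. Chiu, D. Platt and C. Spicer, \emph{Nowhere-vanishing harmonic 1-forms on real loci of K3-fibred Calabi--Yau 3-folds}, arXiv:2606.31224.
\bibitem{CM} D. Cioranescu and F. Murat, \emph{Un terme \'etrange venu d'ailleurs}, Coll\`ege de France Seminar II, Pitman, 1982.
\bibitem{Gr} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.
\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).
\bibitem{He} S. He, \emph{The branched deformations of the special Lagrangian submanifolds}, arXiv:2202.12282.
\bibitem{HS} H.-J. Hein and S. Sun, \emph{Calabi--Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).
\bibitem{Jcount} D. D. Joyce, \emph{On counting special Lagrangian homology 3-spheres}, arXiv:hep-th/9907013.
\bibitem{J3} D. D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. III. Desingularization, the unobstructed case}, Ann. Global Anal. Geom. 26 (2004).
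\bibitem{J5} D. D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications}, J. Differential Geom. 63 (2003).
\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).
\bibitem{Law} G. Lawlor, \emph{The angle criterion}, Invent. Math. 95 (1989).
\bibitem{DLee} D. A. Lee, \emph{Connected sums of special Lagrangian submanifolds}, arXiv:math/0303224.
\bibitem{YLee} Y.-I. Lee, \emph{Embedded special Lagrangian submanifolds in Calabi--Yau manifolds}, Comm. Anal. Geom. 11 (2003).
\bibitem{Lees} J. A. Lees, \emph{On the classification of Lagrange immersions}, Duke Math. J. 43 (1976).
\bibitem{Loh} J. Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. 140 (1994).
\bibitem{McL} R. C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998).
\bibitem{Pac} T. Pacini, \emph{Special Lagrangian conifolds, II: gluing constructions in $\BC^m$}, Proc. London Math. Soc. 107 (2013).
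\bibitem{Sal} S. Salur, \emph{On constructing special Lagrangian submanifolds by gluing}, arXiv:math/0201217.
\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996).
\end{thebibliography}

\end{document}
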